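\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\eps}{\epsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\tw}{\mathrm{tw}}

\title{Constructing Lagrangian embeddings from families of circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an existence $h$-principle for Lagrangian embeddings of closed manifolds into $\C^n$. It applies when the manifold contains a family of circles $P\times S^1$ that crosses a framed even-dimensional sphere exactly once. The regular homotopy class and the Liouville class can both be prescribed, subject to conditions along the family. As an application we determine which closed spin $5$-manifolds with fundamental group $\Z$ have a Lagrangian embedding with zero Maslov class. We do the same, in all dimensions, for products of a circle with a simply connected spin manifold.
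\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Lagrangian embeddings}
Which closed $n$-manifolds embed as Lagrangian submanifolds of $\C^n$? For immersions the question is answered by the $h$-principle of Gromov and Lees. For embeddings, holomorphic discs give further obstructions. The Liouville class cannot vanish \cite{Gr}. An aspherical spin Lagrangian contains a loop of Maslov index two \cite{Fu,Ir}. In even dimensions, a non-trivial connected sum of aspherical spin manifolds does not embed at all \cite{Li2}.

In the other direction, Ekholm, Eliashberg, Murphy and Smith \cite{EEMS} showed that for $n\ge3$ a Lagrangian immersion can be deformed until it has at most two more double points than topology requires. By Gromov's theorem, some error is unavoidable for exact immersions. Surgery \cite{Po} at the remaining double points gives an embedding, but of a different manifold: each surgery adds a sphere bundle over the circle as a connected summand.

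In this paper we exhibit a class of manifolds for which the error disappears once the Liouville class is allowed to be non-zero, so that the $h$-principle holds for embeddings of the manifold itself.

Throughout, $L$ is closed, connected and oriented, of dimension $n\geq3$, and $\lambda_\st=\frac12\sum(x_jdy_j-y_jdx_j)$. A Lagrangian immersion $f\colon L\to\C^n$ has a \emph{Liouville class} $[f^*\lambda_\st]\in H^1(L;\R)$ and induces a trivialization $df\otimes\C$ of $TL\otimes\C$. Lagrangian regular homotopy classes correspond bijectively to homotopy classes $\sigma$ of trivializations. Such a class has a Maslov class $\mu_\sigma\in H^1(L;2\Z)$ and a Whitney index $I(\sigma)$, the algebraic number of double points. For even $n$ the Whitney index is the integer $\pm\chi(L)/2$. For odd $n$ it is a residue mod $2$, which we regard as $0$ or $1$.

Let $S^1=\R/2\pi\Z$. For a real vector bundle $V\to P$, let $V^\tw\to P\times S^1$ be the bundle
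\[
V^\tw=(V\times\R)\big/\big((v,\theta+2\pi)\sim(-v,\theta)\big).
\]
If $V$ has a complex structure $J$, then $[v,\theta]\mapsto e^{J\theta/2}v$ identifies $V^\tw$ with the pull-back of $V$. This covers trivial bundles of even rank and oriented bundles of rank two.

\begin{defn}
Let $m$ be even, $2\le m\le n-1$. A \emph{dual pair} $(Q,S)$ of degree $m$ in $L$ consists of the following.
\begin{enumerate}
\item A submanifold $Q=P\times S^1$ of codimension $m$, with $P$ closed and connected, and an identification of its normal bundle with $V^\tw$ for some $V\to P$.
\item An embedded $m$-sphere $S$ with trivial normal bundle, which meets $Q$ transversely in exactly one point.
\end{enumerate}
We write $\gamma$ for the loop $\mathrm{pt}\times S^1\subset Q$.
\end{defn}

Along $Q$ there is an isomorphism from $TL\otimes\C$ to the pull-back of $(TP\oplus V\oplus\R)\otimes\C$, given by
\begin{equation}\label{eq:kappa}
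\kappa\big(u,[v,\theta],\,c\,\p_\theta\big)=\big(u,\ e^{-i\theta/2}v,\ ie^{i\theta}c\big).
\end{equation}
For a trivialization $\sigma$ of $TL\otimes\C$, the composition $\sigma\kappa^{-1}$ is thus a loop of trivializations of a bundle over $P$. Dividing by its initial value gives a map $(P\times S^1,P\times0)\to (GL_n(\C),1)$. By Bott periodicity this defines a class
\[
\ind_Q(\sigma)\in K(P),\qquad \operatorname{rank}\ind_Q(\sigma)=\tfrac12\big(\mu_\sigma(\gamma)+m-2\big).
\]
We normalize it so that multiplication by $e^{i\theta}$ on a summand $E$ has class $[E]$. If $P$ is a point or an odd-dimensional sphere, then $\ind_Q(\sigma)=0$ says only that $\mu_\sigma(\gamma)=2-m$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $(Q,S)$ be a dual pair in $L$, let $\sigma$ be a trivialization of $TL\otimes\C$ with $\ind_Q(\sigma)=0$, and let $\fa\in H^1(L;\R)$ satisfy $\fa(\gamma)>0$. Then the class $\sigma$ contains a self-transverse Lagrangian immersion $L\to\C^n$ with Liouville class $\fa$ and exactly $|I(\sigma)|$ double points. In particular, if $I(\sigma)=0$ then $\sigma$ contains a Lagrangian embedding with Liouville class $\fa$.
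\end{thm}

Theorem \ref{thm:main} is proved in Section \ref{ssec:proofmain}. It places no restriction on the topology of $L$ away from $Q\cup S$. After scaling, the embeddings fit into any symplectic $2n$-manifold. When $P$ is a point, a dual pair is the same as a summand $S^1\times S^{n-1}$ with $n$ odd. This is the situation of the embeddings in \cite[Corollaries 1.5 and 1.6]{EEMS}.

\begin{remark}
The hypothesis is suggested by the string topology obstruction of Fukaya \cite{Fu,Ir}, in the based loop form of Li \cite{Li1}. Discs of Maslov index $2-m$ come in families of dimension $n-m-1$, and $Q$ models the boundaries of such a family. These discs deform the differential on chains on the based loop space. Since $S$ crosses $Q$ once, the deformed differential should send the class of $S$ to the invertible element $\gamma$, and the obstruction then vanishes. This is only motivation and is not used below. We do not know whether the embedded family $Q$ can be replaced by a map $P\times S^1\to L$. We do not classify all Lagrangian submanifolds.
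\end{remark}

In even dimensions the Whitney index is determined by the Euler characteristic, and we obtain the following, proved in Section \ref{ssec:proofeven}.

\begin{cor}\label{cor:even}\leavevmode
\begin{enumerate}
\item Let $L$ be a $4$-manifold containing an embedded torus and an embedded sphere, both of self-intersection zero, which meet transversely in one point. Suppose that some class in $H^1(L;\R)$ is non-zero on the torus. Then $L$ has a Lagrangian embedding in $\C^4$ if and only if its Euler characteristic and signature vanish. The embedding can be chosen with zero Maslov class.
\item Let $n\ge4$ be even and let $L$ be a connected sum of products of two spheres of positive dimension. Then $L$ has a Lagrangian embedding in $\C^n$ if and only if $\chi(L)=0$ and $b_1(L)>0$.
\end{enumerate}
\end{cor}

\subsection*{The Maslov class}
It was once conjectured that no closed Lagrangian submanifold of $\C^n$ has zero Maslov class. This is true for manifolds of non-positive curvature \cite{Vi}, for spin manifolds with $H^2(L;\Q)=0$ \cite[Theorem K]{FOOO}, and for spin manifolds with $\pi_2(L)=0$ \cite{Li1}. It was disproved in \cite{EEMS} by an embedding of $S^1\times S^2$. Further counterexamples come from this construction by taking connected sums with $3$-manifolds and products; see \cite{DR1}. Dual pairs of degree two show that, in two natural classes of manifolds, the obstruction of Fukaya, Oh, Ohta and Ono is the only one beyond differential topology.

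\begin{thm}\label{thm:maslov}\leavevmode
\begin{enumerate}
\item A closed spin $5$-manifold $L$ with $\pi_1(L)=\Z$ has a Lagrangian embedding in $\C^5$ with zero Maslov class if and only if $p_1(L)=0$ and $b_2(L)$ is even and non-zero.
\item Let $N$ be a closed simply connected spin manifold of dimension $n-1\geq2$. Then $S^1\times N$ has a Lagrangian embedding in $\C^n$ with zero Maslov class if and only if $TN\otimes\C$ is trivial and $b_2(N)\ne0$.
\end{enumerate}
\end{thm}

Theorem \ref{thm:maslov} is proved in Sections \ref{ssec:prooffive} and \ref{ssec:proofproduct}. Part (1) applies, for example, to the mapping torus of any orientation-preserving diffeomorphism of $\#_r(S^2\times S^2)$ whose fixed lattice in $H_2$ has positive even rank. The monodromy may have infinite order on homology. Such a manifold is then neither a product with a circle nor a connected sum with $S^1\times S^4$.

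\subsection*{Plan of the paper}
We first construct a singular exact Lagrangian in which the circles of $Q$ are collapsed to points, and then open the circles up again. Section \ref{sec:loose} recalls what we need about loose Legendrians \cite{Mur} and Lagrangian caps \cite{EM}. Section \ref{sec:cones} describes the singularity and its smoothing. It also contains the key step: the handle supplied by $S$ makes the link of the singular locus loose. Section \ref{sec:proofs} contains the proofs of the main results, and Appendix \ref{app} an explicit computation of a front.

The idea of capping off a non-exact filling of a loose Legendrian comes from \cite{EEMS}, as described in \cite{DR1}. Our cone is the Harvey--Lawson cone \cite{HL} when $m=2$, and for all $m$ it belongs to a family studied by Lee and Wang \cite{LW}. Spreading a non-exact local smoothing over a compact Lagrangian by a closed $1$-form is familiar from Joyce's work \cite{Jo}. The handle is of the kind constructed in \cite{BST,DR2}. Statements in \cite{EEMS} and \cite{EM} are numbered as in the arXiv versions.

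\section{Loose Legendrian knots and Lagrangian caps}\label{sec:loose}

\subsection{Loose charts}
Let $Y$ be a contact manifold of dimension $2n-1\geq5$. Consider a Legendrian arc in a ball $B\subset\R^3_\st$ that has a single Reeb chord and whose front has one cusp and one transverse crossing. Take the product of $B$ with $\{|q|<\rho,\ |p|<\rho\}\subset T^*\R^{n-2}$, and the product of the arc with the zero section. The resulting pair is a \emph{loose chart} if $\rho^2$ is large compared with the length of the chord. A connected Legendrian in $Y$ is \emph{loose} if it contains a loose chart; see \cite{Mur} and \cite[Section 7.7]{CE}. This is equivalent to the definitions used in \cite{EM,EEMS}.

\begin{lemma}\label{lm:chart}
Let $\Lambda\subset Y$ be a connected Legendrian and $O\subset\R^{n-2}$ a non-empty open set. Suppose that under a contact embedding $J^1((r_0,\infty)\times O)\to Y$ the preimage of $\Lambda$ has front
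\[
z=\pm h(r),\qquad r_0<r\le R.
\]
Suppose that the two graphs meet in a cusp edge over $r=R$, and that on $(r_0,R)$ the function $h$ has exactly one zero, which is simple, and exactly one critical point. Then $\Lambda$ is loose.
\end{lemma}

\begin{proof}
The preimage is the product of an arc as above with the zero section of $T^*O$. The momentum $p$ is unbounded. The rescaling $(q,p)\mapsto(Cq,p/C)$ therefore gives charts with arbitrarily large $\rho$.
\end{proof}

\subsection{Caps and double points}
An exact symplectic manifold $(X,d\lambda)$ has a \emph{negative end} if it contains the negative half of the symplectization of a contact manifold $Y$ as a closed subset, compatibly with $\lambda$. A proper Lagrangian immersion is \emph{cylindrical at $-\infty$} if far down this end it is the cylinder over a Legendrian submanifold of $Y$.

\begin{thm}[{\cite[Theorem 2.3]{EM}}]\label{thm:caps}
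Let $(X,\lambda)$ be a simply connected exact symplectic $2n$-manifold with a negative end, $n\ge3$. Let $g\colon C\to X$ be a proper, exact, self-transverse Lagrangian immersion of a connected manifold, with finitely many double points. Suppose that $I(g)=0$ and that $g$ is cylindrical at $-\infty$ over a connected loose Legendrian. If $n=3$, suppose also that arbitrarily large balls embed symplectically in $X\setminus g(C)$. Then a compactly supported Hamiltonian regular homotopy connects $g$ to an embedding.
\end{thm}

The next lemma is needed only when $I(\sigma)\ne0$.

\begin{lemma}\label{lm:cylinder}
Let $\Lambda\subset Y$ be a closed connected oriented loose Legendrian. Let $d\in\Z$ if $n$ is even and $d\in\{0,1\}$ if $n$ is odd. There is an exact self-transverse Lagrangian immersion of $\R\times\Lambda$ into the symplectization of $Y$ with exactly $|d|$ double points and Whitney index $d$. It is cylindrical over $\Lambda$ at $-\infty$ and over a loose Legendrian at $+\infty$.
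\end{lemma}

\begin{proof}
By \cite[Lemmas 2.1 and 3.2]{EEMS} there is a cylinder with one double point from any Legendrian to its stabilization, and another in the opposite direction. For even $n$ the two double points have opposite signs. (The signs themselves, on which see \cite{LS}, play no role here.) Stabilizations are loose, and every loose Legendrian is the stabilization of a loose one \cite[Corollary 2.5]{EEMS}. Concatenate $|d|$ cylinders of the appropriate kind. The result is exact because $\lambda$ vanishes on its negative end.
\end{proof}

\section{Lagrangian immersions with a family of conical points}\label{sec:cones}
In this section we fix a dual pair $(Q,S)$ of degree $m$ and a class $\fa$ with $\fa(\gamma)>0$. Put $k=\dim P=n-m-1$. We give $V$ a metric and identify an open tubular neighborhood $T$ of $Q$ with $V^\tw$.

\subsection{The family of cones}\label{ssec:model}
For $c\ge0$ consider the map
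\begin{equation}\label{eq:cone}
A_c(\xi,\theta)=\Big(e^{-i\theta/2}\xi,\ \ e^{i\theta}\sqrt{\tfrac c\pi+\tfrac12|\xi|^2}\,\Big)\in\C^m\times\C ,
\end{equation}
where $\xi\in\R^m$ and $(\xi,\theta+2\pi)\sim(-\xi,\theta)$. We compute
\begin{equation}\label{eq:liouville}
A_c^*\lambda_\st=-\tfrac14|\xi|^2d\theta+\tfrac12\big(\tfrac c\pi+\tfrac12|\xi|^2\big)d\theta=\tfrac{c}{2\pi}\,d\theta .
\end{equation}
Where the last coordinate is non-zero, it determines $\theta$, and then the others determine $\xi$. Hence $A_c$ is a Lagrangian embedding for $c>0$. The map $A_0$ collapses the circle $\xi=0$ to the origin, and its image is the cone over a connected Legendrian $\Lambda_m\subset S^{2m+1}$. All these maps are $O(m)$-equivariant. The moment map of $O(m)$ vanishes on their images, because the first component in \eqref{eq:cone} is a complex multiple of a real vector.

Let $Z$ be the total space of $V\oplus\R\to P$, and let $M=T^*Z$. An orthonormal frame of $V$ over a chart $D\subset P$ identifies $M|_D$ with $T^*D\times\C^{m+1}$. A change of frame rotates $\C^m$ and adds to the momentum $p\in T^*D$ a term linear in the moment map. The local forms
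\[
\lambda_M=\lambda_\st-p\,dq
\]
agree on overlaps. Indeed, $\lambda_M$ differs from the canonical form $-y\,dx-p\,dq$ by the differential of the globally defined function $\frac12\langle x,y\rangle$. The Liouville flow of $\lambda_M$ expands the fibres of $M\to P$. Thus $M\setminus P$ is the symplectization of a closed contact manifold $Y$.

Choose a closed $1$-form $\beta$ on $P$ such that $\beta+\frac{\fa(\gamma)}{2\pi}d\theta$ represents $\fa|_Q$. For $t\ge0$ define $j_t\colon T\to M$ in the local charts by
\[
j_t(q,\xi,\theta)=\big(q,\ p=-t\beta(q),\ A_{t\fa(\gamma)}(\xi,\theta)\big).
\]
These formulas agree on overlaps because the moment map vanishes. The maps $j_t$ have the following properties.
\begin{enumerate}
\item[(J1)] For $t>0$, $j_t$ is a Lagrangian embedding, and $[j_t^*\lambda_M]=t\fa|_T$ by \eqref{eq:liouville}.
\item[(J2)] For $t>0$, the map $dj_t\otimes\C$ along $Q$ is homotopic to $\kappa$. Here we identify $TM$ with the pull-back of $TM|_P=(TP\oplus V\oplus\R)\otimes\C$.
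\item[(J3)] The map $j_0$ embeds $T\setminus Q$ as the cylinder over a closed connected Legendrian $\Lambda\subset Y$, which is a copy of the unit normal bundle of $Q$. As $t\to0$, the maps $j_t$ converge to $j_0$ uniformly on compact subsets of $T$, and smoothly on compact subsets of $T\setminus Q$.
\end{enumerate}
For (J2), differentiate \eqref{eq:cone} at $\xi=0$ and compare with \eqref{eq:kappa}.

\subsection{Smoothing}\label{ssec:smoothing}
Suppose that a neighborhood of $P\subset M$ is embedded symplectically in $\C^n$. Suppose also that $\lambda$ is a primitive of the standard symplectic form that equals $\lambda_M$ near $P$. Then $X=(\C^n\setminus P,\lambda)$ has a negative end modeled on $Y$. By a \emph{conical immersion} we mean an exact self-transverse Lagrangian immersion $f_0\colon L\setminus Q\to X$ that coincides with $j_0$ near $Q$. It is proper and has finitely many double points.

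Let $T_1$ be a small closed tube around $Q$. For small $t>0$, the trivialization of $TL\otimes\C$ induced by $j_t$ on $T_1$ and the one induced by $f_0$ outside $T_1$ are close along $\p T_1$, by (J3). They therefore glue to a homotopy class of trivializations $\sigma(f_0)$ on $L$. This class does not depend on $T_1$ or $t$. It is unchanged by compactly supported Lagrangian regular homotopies of $f_0$.

\begin{lemma}\label{lm:smoothing}
For every conical immersion $f_0$ there is a self-transverse Lagrangian immersion $L\to\C^n$ in the class $\sigma(f_0)$, with Liouville class $\fa$, whose double points correspond bijectively to those of $f_0$ and have the same signs.
\end{lemma}

\begin{proof}
Choose closed tubes $T_1\subset\operatorname{int}T_2$ so small that $f_0=j_0$ near $T_2$ and that $T_2$ contains no preimage of a double point. Let $K=L\setminus\operatorname{int}T_1$. Extend $f_0$ to a symplectic immersion of a neighborhood of the zero section of the cotangent bundle, over a slight enlargement of $K$. Since $f_0$ is exact, the graph of a small closed form $\eta$ has Liouville class $[\eta]$.

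Over the collar $T_2\cap K$, for small $t$, the image of $j_t$ is the graph of a closed form $\eta_t$, and $\eta_t\to0$ smoothly. By (J1) this form represents $t\fa$. Fix a closed form $\eta$ on $L$ representing $\fa$. Then $\eta_t=t\eta+du_t$ on the collar, and we may choose $u_t\to0$ smoothly. Let $\rho$ be a cut-off function equal to $1$ near $\p T_1$ and to $0$ near $\p T_2$ and outside $T_2$. The graph of $t\eta+d(\rho u_t)$ over $K$ fits together with $j_t$ on the inner tube. This gives a Lagrangian immersion $f_t\colon L\to\C^n$ in the class $\sigma(f_0)$.

The Liouville class of $f_t$ equals $t\fa$ on $K$. It then equals $t\fa$ on $L$, since $Q$ has codimension at least two and so $H^1(L)\to H^1(K)$ is injective.

The map $f_t$ is $C^1$-close to $f_0$ on $K$, and it is an embedding near $T_2$. Its restriction to $T_1$ has image close to $P\cup j_0(T_1\setminus Q)$, which is disjoint from the compact set $f_0(L\setminus\operatorname{int}T_2)$. So for small $t$ the double points of $f_t$ are small perturbations of those of $f_0$. Finally, scale by $t^{-1/2}$.
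\end{proof}

\subsection{A handle that makes the link loose}\label{ssec:handle}
Choose a chart $D\cong\R^k$ on $P$ and the origin of $\theta$ so that $S$ meets $Q$ at $(q,\theta)=(0,0)$. We may assume that near this point $S$ is a fibre of $T$. The \emph{meridian} is the sphere $\{q=0,\ \theta=0\}\subset\Lambda$, framed by $(\p_\theta,\p_q)$.

Let $W\subset L$ be a regular neighborhood of $Q\cup S$. The normal bundle of $S$ is trivial, so $W$ is obtained from a closed tube around $Q$ by attaching an $m$-handle along the meridian with this framing. The boundary $\p W$ is connected, because the meridian does not separate $\Lambda$.

We use coordinates $(x,y,q,p,z)$ on $J^1(\R^m\times\R^k)$, with contact form $\alpha=dz-y\,dx-p\,dq$.

\begin{lemma}\label{lm:front}
There is a contact embedding $J^1(\R^m\times\R^k)\to Y$ under which the preimage of $\Lambda$ has front $z=\pm h(|x|)$, $|x|\le R$. The two graphs meet in a cusp edge over $|x|=R$. On $(0,R)$ the function $h$ is positive with exactly one critical point, and $h(r)=r+r^3/3$ for $r\le\delta$, for some $\delta>0$.

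Near $x=0$ the Legendrian is parametrized by
\begin{equation}\label{eq:nearcone}
x=rv,\quad y=(1+r^2)v,\quad z=r+r^3/3,\quad p=0,\qquad |r|<\delta,\ v\in S^{m-1}.
\end{equation}
The meridian is $\{r=0,\ q=0\}$, with the framing $(\p_r,\p_q)$.
\end{lemma}

\begin{proof}
The hypersurface $T^*D\times S^{2m+1}\subset M$ is transverse to the Liouville flow and meets each trajectory at most once. It is therefore an open subset of $Y$, and in it $\Lambda$ is $D\times\Lambda_m$.

In Appendix \ref{app} we give a contactomorphism from $S^{2m+1}$ minus a point to $J^1\R^m$. It takes $\Lambda_m$ to a Legendrian with front $z=\pm h_0(|x|)$ and the sphere $\theta=0$ to the locus $x=0$. Here $h_0$ is positive on $(0,R)$, extends to a smooth odd function near $0$ with $h_0'(0)>0$, and defines a cusp at $R$.

Choose $h$ as in the statement and equal to $h_0$ near $R$. Every convex combination of $h_0$ and $h$ has the properties just listed for $h_0$, and so defines an embedded Legendrian. By isotopy extension we may replace $h_0$ by $h$.

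Finally, a contactomorphism that multiplies the contact form by $e^u$ extends to the product with $T^*D$ by $(q,p)\mapsto(q,e^up)$. This extension preserves the zero section.
\end{proof}

The chart in Lemma \ref{lm:front} contains the entire cotangent fibres over $D$. For this reason a surgery at a single point of $P$ is enough to create a loose chart.

\begin{lemma}\label{lm:handle}
There is an exact Lagrangian embedding of $\operatorname{int}W\setminus Q$ into the symplectization of $Y$ that coincides with $j_0$ near $Q$ and is cylindrical at $+\infty$ over a connected loose Legendrian $\Lambda'$.
\end{lemma}

\begin{proof}
We modify the cylinder over $\Lambda$ inside the region $|x|<\delta$ of the chart of Lemma \ref{lm:front}. In this region $\Lambda$ is exactly the set \eqref{eq:nearcone}.

\smallskip
\emph{Step 1: a generating family.} Put $\hat z=z-x\cdot y$, so that $\alpha=d\hat z+x\,dy-p\,dq$. We now regard $(y,q)$ as the base coordinates. On \eqref{eq:nearcone} we have $r^2=|y|-1$ and $\hat z=-\frac23r^3$. So this part of $\Lambda$ is generated by the family $\frac13r^3-(|y|-1)r$, with fibre variable $r$.

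Fix $0<\eps<\delta^2$. Choose smooth even convex functions $g_\pm$ on $\R$ with $g_\pm''(0)>0$ such that
\[
g_-(\rho)=\rho-1\ \text{ for }\rho\ge\tfrac12,\qquad
g_+(\rho)=\rho-1\ \text{ for }\rho\ge1+\eps,\qquad g_+>0 .
\]
By convexity, $g_-\le g_+$ and $0<g_\pm'(\rho)\le1$ for $\rho>0$. Also $g_-(0)<0$.

Let $\vartheta\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with $\vartheta'>0$ in between. For $s>0$ put
\[
\tau=\vartheta\big(2\vartheta(s-1)-|q|^2\big),\qquad
g(s,y,q)=(1-\tau)\,g_-(|y|)+\tau\, g_+(|y|).
\]
Then $\p_sg\ge0$. As a function of $y$, the only critical point of $g$ is a non-degenerate minimum at $y=0$. Its value there vanishes for exactly one value $\tau_0\in(0,1)$ of $\tau$. Consequently $g$, $\nabla_yg$ and $\nabla_qg$ vanish simultaneously at exactly one point $(s_0,0,0)$. At that point $\p_sg>0$, and $g$ has a non-degenerate maximum in $q$. In particular $0$ is a regular value of $g$.

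\smallskip
\emph{Step 2: the cobordism.} Write the symplectization as $\{s>0\}$ with Liouville form
\[
s\alpha=d(s\hat z)-\hat z\,ds+sx\,dy-sp\,dq .
\]
This identifies it with a cotangent bundle, with momenta $(\hat z,-sx,sp)$ dual to $(s,y,q)$. The family $\Phi=s(\frac13r^3-gr)$ generates an exact Lagrangian immersion of the manifold
\[
E=\{(s,y,q,r):\ r^2=g(s,y,q),\ |y|<1+\delta^2\},
\]
given by
\[
x=r\nabla_yg,\qquad p=-r\nabla_qg,\qquad \hat z=-r\big(\tfrac23r^2+s\,\p_sg\big).
\]
Two points of $E$ over the same $(s,y,q)$ have opposite $r$. Since $\hat z$ has the sign of $-r$, the immersion is an embedding. Its image lies in $|x|<\delta$, because $|r|<\delta$ and $|\nabla_yg|\le1$.

It agrees with the cylinder over \eqref{eq:nearcone} where $s\le1$, where $|q|^2\ge2$, and where $|y|\ge1+\eps$. It is cylindrical for $s\ge2$. Inserting it in the cylinder over $\Lambda$ therefore gives an embedded Lagrangian cobordism from $\Lambda$ to a Legendrian $\Lambda'$.

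By Step 1, the function $s$ has exactly one critical point on this cobordism, and it is non-degenerate of index $m$. The disc $\{r=0,\ q=0\}\subset E$ descends from it to the meridian, and is framed by $(\p_r,\p_q)$. So the cobordism is the trace of the surgery that defines $W$, and $\Lambda'\cong\p W$ is connected. It is exact, because $m\ge2$ and so its first cohomology injects into that of its negative end.

\smallskip
\emph{Step 3: looseness.} For $s\ge2$ and $|q|<1$ we have $\tau=1$. There $E$ consists of the two sheets $r=\pm\sqrt{g_+(|y|)}$. The function $G(y)=\frac23g_+(|y|)^{3/2}$ is positive and has positive definite Hessian. Its gradient maps $\{|y|<1+\delta^2\}$ diffeomorphically onto $\{|x|<\delta\}$.

On the sheet $r>0$ we have $x=\nabla G(y)$ and
\[
z=\hat z+x\cdot y=x\cdot y-G(y).
\]
So in the original front projection this sheet is the graph $z=\tilde h(|x|)$ of the Legendre transform of $G$. The other sheet is the graph $z=-\tilde h(|x|)$. The function $\tilde h$ satisfies $\tilde h(0)=-G(0)<0$, has positive derivative on $(0,\delta)$, and equals $h$ near $\delta$. Extend it by $h$ to $[0,R]$.

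Thus over $|q|<1$ the front of $\Lambda'$ is $z=\pm\tilde h(|x|)$. On $(0,R)$ the function $\tilde h$ has one zero, which is simple, and one critical point. Pass to polar coordinates on $\R^m\setminus0$, and let $O$ be a coordinate patch in $S^{m-1}\times\{|q|<1\}$. Lemma \ref{lm:chart} then shows that $\Lambda'$ is loose.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}\label{ssec:proofmain}
By Lemma \ref{lm:smoothing} it suffices to construct a conical immersion $f_0$ with $\sigma(f_0)=\sigma$ and exactly $|I(\sigma)|$ double points.

\smallskip
\emph{Step 1: the singular locus.} Since $\dim Q\le n-2$, maps $Q\to GL_n(\C)$ are in the stable range. The hypothesis $\ind_Q(\sigma)=0$ therefore says that $\sigma|_Q$ is homotopic to $\sigma_P\kappa$, for some trivialization $\sigma_P$ of $(TP\oplus V\oplus\R)\otimes\C$.

We regard $\sigma_P$ as a trivialization of $TZ\otimes\C$. By the Gromov--Lees theorem it is induced by an exact Lagrangian immersion $Z\to\C^n$. Generically the preimages of double points form a countable set in $Z$. After a small isotopy of $Z$ they miss $P$, so that a neighborhood of $P$ in $Z$ is embedded. Weinstein's theorem extends this to a symplectic embedding of a neighborhood of $P$ in $M$, whose differential is homotopic to $\sigma_P$.

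Both $\lambda_\st$ and $\lambda_M$ are exact on $P$, so near $P$ they differ by the differential of a function. Cutting off this function gives a primitive $\lambda$ as in Section \ref{ssec:smoothing}. The manifold $X=\C^n\setminus P$ is simply connected, since $P$ has codimension greater than two.

\smallskip
\emph{Step 2: the neighborhood of $Q\cup S$.} Take the cobordism of Lemma \ref{lm:handle}, and attach to its top the cylinder of Lemma \ref{lm:cylinder} with $d=I(\sigma)$. We get an exact Lagrangian immersion $e$ of $\operatorname{int}W\setminus Q$ into the symplectization of $Y$. It has $|I(\sigma)|$ double points and Whitney index $I(\sigma)$. It equals $j_0$ near $Q$ and is cylindrical at the top over a connected loose Legendrian $\Lambda''$. By the negative Liouville flow we can push its non-cylindrical part as far down the negative end of $X$ as we wish. We truncate it at a level above this part.

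As in Section \ref{ssec:smoothing}, $e$ and $j_t$ together define a trivialization of $TL\otimes\C$ over $W$. By (J2) it is homotopic to $\sigma$ over $Q$. The manifold $W$ is homotopy equivalent to $Q\vee S^m$, and $\pi_m(U(n))=0$ because $m$ is even and $m<2n$. So the two trivializations are homotopic over all of $W$. After a homotopy of $\sigma$ we may assume that they are equal.

\smallskip
\emph{Step 3: the cap.} Let $C$ be $L\setminus\operatorname{int}W$ with a cylindrical end attached to its boundary. It is connected because $\p W$ is. Map its end to the cylinder over $\Lambda''$. This map extends continuously to $C\to\C^n$, and by general position the extension misses $P$, since $n+k<2n$. Together with $\sigma|_C$ it is a formal Lagrangian immersion into $X$ that is genuine on the end.

Apply the relative $h$-principle for Legendrian immersions \cite[Chapter 16]{EMi} in the contact manifold $X\times\R$, and project to $X$. We obtain an exact Lagrangian immersion $g\colon C\to X$ that is cylindrical over $\Lambda''$ and induces $\sigma|_C$ up to homotopy relative to the end. We may take it to be self-transverse.

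Push the non-cylindrical part of $e$ down to a region of the negative end that $g$ meets only in the cylinder over $\Lambda''$. Then $e$ and $g$ glue to a conical immersion. It is exact, because both pieces are exact and they are glued along a connected hypersurface. Its class is $\sigma$, and its double points are those of $e$ together with those of $g$. By Lemma \ref{lm:smoothing},
\[
I(\sigma)=I(e)+I(g),\qquad\text{so}\qquad I(g)=0 .
\]

The image of $g$ is bounded in $\C^n$, so its complement in $X$ contains arbitrarily large balls. By Theorem \ref{thm:caps}, a compactly supported Hamiltonian regular homotopy takes $g$ to an exact embedding $g_1$. Push $e$ further down, below the support of this homotopy, and glue it to $g_1$. The result is a conical immersion in the class $\sigma$ whose only double points are the $|I(\sigma)|$ double points of $e$. \qed

\subsection{Proof of Corollary \ref{cor:even}}\label{ssec:proofeven}
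Multiplying the first coordinate of a trivialization by a map $u\colon L\to U(1)$ adds $2[u]$ to its Maslov class. So the Maslov class of $\sigma$ can be given any value in $H^1(L;2\Z)$.

(1) For an oriented $4$-manifold, $TL\otimes\C$ is trivial exactly when the signature vanishes, and $I(\sigma)=0$ exactly when $\chi(L)=0$. So the conditions are necessary. Conversely, write the torus as $P\times S^1$ with $P$ a circle and with $\gamma$ non-zero in $H_1(L;\R)$. Together with the sphere it is a dual pair of degree two. If $\mu_\sigma=0$ then $\ind_Q(\sigma)=0$, and Theorem \ref{thm:main} applies.

(2) The conditions are necessary by Whitney's formula and Gromov's theorem \cite{Gr}. Assume that they hold. If all the spheres have odd dimension, then $\chi(L)=0$ forces $L$ to have just one summand. In that case $L=S^1\times S^{n-1}$, which embeds by \cite{ALP}.

Otherwise $L$ has a summand $S^m\times S^{n-m}$ with $m$ even. Let $S=S^m\times\mathrm{pt}$. Choose an embedded loop $\gamma$, away from this summand, whose homology class is primitive. Thicken it to $S^1\times D^{n-m}$, and let $Q$ be the ambient connected sum of $\p(S^1\times D^{n-m})$ with $\mathrm{pt}\times S^{n-m}$, along an arc that avoids $S$. Then $Q\cong S^{n-m-1}\times S^1$ has trivial normal bundle, and $(Q,S)$ is a dual pair.

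As $L$ is stably parallelizable, $TL\otimes\C$ is trivial. Choose $\sigma$ with $\mu_\sigma(\gamma)=2-m$. Since $n-m-1$ is odd, $\ind_Q(\sigma)=0$, and Theorem \ref{thm:main} applies. \qed

\subsection{Proof of Theorem \ref{thm:maslov}(1)}\label{ssec:prooffive}
Let $L$ be a closed spin $5$-manifold with $\pi_1(L)=\Z$. The group $H^4(L;\Z)\cong\Z$ is torsion free. Hence if $p_1(L)=0$ then $L$ is stably parallelizable, and $TL\otimes\C$ is trivial. Conversely, if $TL\otimes\C$ is trivial then $p_1(L)=0$.

Every Lagrangian immersion of an oriented $5$-manifold with $w_2w_3=0$ has Whitney index $b_0+b_1+b_2$ mod $2$; see \cite{Au} and \cite[Theorem 4.1(3)]{EEMS}. In our case this is $b_2(L)$ mod $2$. By \cite[Theorem K]{FOOO}, a closed spin Lagrangian in $\C^n$ with zero Maslov class has $b_2\neq0$. So the conditions are necessary.

For the converse we must find a dual pair. We use ambient surgery in codimension two, in the spirit of \cite{Su}.

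\begin{lemma}\label{lm:dehn}
Let $Q$ be a closed connected oriented $3$-dimensional submanifold of a spin $5$-manifold $L$. Let $S$ be an embedded $2$-sphere meeting $Q$ transversely in one point. Let $c\subset Q\setminus S$ be a framed knot that is contractible in $L$. Then the result of surgery on $c$ embeds in $L$. The embedding agrees with $Q$ outside a neighborhood of $c$ and meets $S$ only in the same point.
\end{lemma}

\begin{proof}
The sphere $S$ shows that a meridian of $Q$ is contractible in $L\setminus Q$. Since $S$ has codimension three, it follows that $\pi_1(L\setminus(Q\cup S))\to\pi_1(L)$ is injective.

Let $(\nu,\nu')$ be a framing of the normal bundle of $Q$ along $c$. The push-off of $c$ along $\nu$ is contractible in $L\setminus(Q\cup S)$. By general position, $c$ bounds an embedded disc $\Delta$ that leaves $Q$ in the direction $\nu$ and has interior disjoint from $Q\cup S$.

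Let $(e_1,e_2)$ be the given framing of $c$ in $Q$. Then $(e_1,e_2,\nu')$ frames the normal bundle of $\Delta$ along $c$. The obstruction to extending this framing over $\Delta$ lies in $\pi_1(SO(3))=\Z/2$. It depends only on whether the loop of frames $(\dot c,\nu,e_1,e_2,\nu')$ lifts to the spin structure of $L$. Adding one full turn to $(\nu,\nu')$ changes the answer. So we may choose $\nu$, and then $\Delta$, for which the framing extends.

Thickening $\Delta$ in the directions $e_1,e_2$ gives an embedded $D^2\times D^2$ that meets $Q$ in $S^1\times D^2$. Replace $S^1\times D^2$ by $D^2\times S^1$ and round the corners.
\end{proof}

Assume now that $p_1(L)=0$ and that $b_2(L)$ is even and non-zero. Let $\fa$ generate $H^1(L;\Z)$. Since $H_2(\Z)=0$, every class in $H_2(L)$ is spherical. So there are an embedded sphere $S$ and a complex line bundle that has degree one on $S$. The normal bundle of $S$ is trivial because $L$ is spin.

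Choose a transverse section of the line bundle with exactly one zero on $S$. Let $Q_0$ be the component of its zero set that meets $S$. Thicken a loop generating $\pi_1(L)$ to $S^1\times D^3$, disjoint from $Q_0\cup S$. Taking the ambient connected sum of $Q_0$ with the boundary of this thickening, we arrange that $\fa|_{Q_0}$ is primitive.

Let $F\subset Q_0$ be a connected surface dual to $\fa$. Choose disjoint curves on $F$ that cut it into a connected planar surface, and frame them by $F$. The class $\fa$ vanishes on them, so they are contractible in $L$. Surgery on them by Lemma \ref{lm:dehn} compresses $F$ to a sphere. The new submanifold is therefore $(S^2\times S^1)\#Q_1$, with $\fa$ dual to $S^2$.

By the Lickorish--Wallace theorem, surgery on a framed link in $Q_1$ turns $Q_1$ into $S^3$. The class $\fa$ vanishes on the components of this link as well. Applying Lemma \ref{lm:dehn} again, we get a submanifold $Q\cong S^2\times S^1$ with $\fa(\gamma)=1$ that meets $S$ transversely in one point. Its normal bundle is an oriented plane bundle. It is pulled back from $S^2$, because $H^2(Q)=H^2(S^2)$. So $(Q,S)$ is a dual pair of degree two.

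Choose a trivialization $\sigma$ with $\mu_\sigma=0$. Then $\ind_Q(\sigma)$ has rank zero, so it lies in $\widetilde K(S^2)\cong\pi_3(U)$. The Pontryagin--Thom collapse $L\to S^3$ of the framed sphere $S$ has degree $\pm1$ on $Q$. Compose it with a suitable map $S^3\to U(5)$ and multiply $\sigma$ by the result. This makes $\ind_Q(\sigma)$ zero and does not change $\mu_\sigma$. Since $b_2(L)$ is even, $I(\sigma)=0$. Theorem \ref{thm:main} now gives the embedding. \qed

\subsection{Proof of Theorem \ref{thm:maslov}(2)}\label{ssec:proofproduct}
We need to know how the Whitney index depends on the trivialization; compare \cite{Au}.

\begin{lemma}\label{lm:whitney}
Let $n$ be odd. For $g\colon L\to U(n)$, let $E_g\to L\times S^1$ be the bundle with clutching function $g$. Then
\[
I(g\sigma)-I(\sigma)=\big\langle w_{n+1}(E_g-TL),[L\times S^1]\big\rangle\pmod2 .
\]
\end{lemma}

\begin{proof}
Join immersions in the two classes by a generic smooth homotopy $f_s$. The double curves of its trace end at the double points of $f_0$ and $f_1$, and at the cross-caps, where $df_s$ is not injective. So the left hand side counts cross-caps mod $2$. Gluing the two ends by $g$ turns $df_s$ into a generic bundle map $TL\to E_g$ over $L\times S^1$. By the Thom--Porteous formula, the locus where this map is not injective is dual to $w_{n+1}(E_g-TL)$.
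\end{proof}

Let $L=S^1\times N$. If $TL\otimes\C$ is trivial, then $TN\otimes\C$ is stably trivial, and hence trivial for dimension reasons. Since $b_2(L)=b_2(N)$, necessity follows from \cite[Theorem K]{FOOO}.

Assume that $TN\otimes\C$ is trivial and $b_2(N)\neq0$. Then $n\ne4$. If $n=3$ then $N=S^2$, which is \cite[Corollary 1.6]{EEMS}. If $n=5$ then $N$ has signature zero, so $b_2(N)$ is even and part (1) applies. Let $n\geq6$.

Choose an embedded sphere $S\subset N$ and a complex line bundle $\ell\to N$ of degree one on $S$. The normal bundle of $S$ in $L$ is trivial because $L$ is spin. Let $P'$ be the zero set of a transverse section of $\ell$ with exactly one zero on $S$, and let $P$ be the component of $P'$ that meets $S$. Then $Q=P\times S^1$ and $S$ form a dual pair of degree two, with $V=\ell|_P$.

Let $\varphi\colon N\to\C^{n-1}$ be a self-transverse Lagrangian immersion. Let $\sigma_0$ be the class of the product immersion $(e^{i\theta},\varphi)$. If $u\colon N\to\R$ separates the two preimages of each double point, then $((1+\eps u)e^{i\theta},\varphi)$ is a smooth embedding for small $\eps>0$. So $I(\sigma_0)=0$.

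Under the identification of $V^\tw$ with the pull-back of $V$, the map $\kappa$ acts on $V\otimes\C$ by $e^{-i\theta/2}e^{-J\theta/2}$. This is $e^{-i\theta}$ on the summand $\ell|_P$ and the identity on its conjugate. On $\p_\theta$ the maps $\kappa$ and $\sigma_0$ agree. Hence $\ind_Q(\sigma_0)=[\ell|_P]$.

Embed $\ell$ in the trivial bundle $\C^n$ over $N$. Let $g\colon L\to U(n)$ act by $e^{-i\theta}$ on $\ell$ and trivially on its complement, and put $\sigma=g\sigma_0$. Then $\ind_Q(\sigma)=0$. In particular $\mu_\sigma(\gamma)=0$, so $\mu_\sigma=0$.

By Theorem \ref{thm:main}, it remains to show that $I(\sigma)=0$. For even $n$ this holds because $\chi(L)=0$. Let $n=2d+1$ with $d\ge3$, and put $a=c_1(\ell)$. If $\omega$ generates $H^2(S^1\times S^1;\Z/2)$, then
\[
w(E_g)=\frac{1+a+\omega}{1+a}=1+\frac{\omega}{1+a}.
\]
Also $w(N)^{-1}=w(N)$, because $TN\oplus TN$ is trivial. Since $w(P')$ is the restriction of $w(N)/(1+a)$, Lemma \ref{lm:whitney} gives
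\[
I(\sigma)=\Big\langle\frac{w(N)}{1+a},[N]\Big\rangle=\chi(N)+\chi(P')\pmod 2 .
\]

The Euler characteristic of a closed oriented manifold of even dimension is congruent to its signature mod $2$. The Pontryagin classes of $N$ vanish. So $N$ has signature zero, and the signature theorem gives
\[
\operatorname{sign}(P')=\langle\tanh a,[N]\rangle=\tanh^{(d)}(0)\cdot\frac{\langle a^d,[N]\rangle}{d!}.
\]
The last factor equals $\langle e^a\widehat A(N),[N]\rangle$, which is an integer because $N$ is spin. The derivatives of $\tanh$ at $0$ are integers, and those of order at least two are even, since $\tanh''=-2\tanh\cdot\tanh'$. Hence $I(\sigma)=0$. \qed

\appendix
\section{The front of the link}\label{app}
Write points of $S^{2m+1}\subset\C^m\times\C$ as $(\zeta,w)$. For $w\neq-1$ put
\[
x=\operatorname{Im}\frac{\zeta}{1+w},\qquad
y=-2\operatorname{Re}\frac{\zeta}{1+w},\qquad
z=-\operatorname{Im}\frac1{1+w}+\frac12\,x\cdot y .
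\]
This form of the Cayley transform is a diffeomorphism from $S^{2m+1}\setminus\{(0,-1)\}$ to $J^1\R^m$. Using $|\zeta|^2=1-|w|^2$, one finds
\[
dz-y\,dx=\frac{2\lambda_\st}{|1+w|^2},
\]
so it is a contactomorphism.

Let $b=1/\sqrt3$ and $\phi=\theta/2$. By \eqref{eq:cone}, the link $\Lambda_m$ consists of the points
\[
(\zeta,w)=\big(-\sqrt2\,b\,e^{-i\phi}v,\ b\,e^{2i\phi}\big),\qquad v\in S^{m-1},\quad -\tfrac\pi2\le\phi\le\tfrac\pi2 .
\]
Put $\Delta=|1+w|^2=(1+b)^2-4b\sin^2\phi$. Then $x=r(\phi)v$ and $y=\pi_y(\phi)v$, where
\begin{align*}
r&=\sqrt2\,b\,\frac{\sin\phi+b\sin3\phi}{\Delta}=\sqrt2\,b\,\sin\phi\,\Big(1+\frac{b-b^2}{\Delta}\Big),\\
\pi_y&=2\sqrt2\,b\,\frac{\cos\phi+b\cos3\phi}{\Delta}=2\sqrt2\,b\,\frac{\cos\phi\,(1-3b+4b\cos^2\phi)}{\Delta}.
\end{align*}

The first formula shows that $r$ is an odd function of $\sin\phi$ with positive derivative on $[-1,1]$. Let $R=r(\pi/2)$. The height $z$ is an odd function of $\phi$ alone. So $z=h_0(r)$ for a smooth odd function $h_0$ on $(-R,R)$, and $h_0'(r)=\pi_y$. Thus the front of $\Lambda_m$ is $z=\pm h_0(|x|)$, and the sphere $\theta=0$ is the locus $x=0$.

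Since $3b>1$, the function $\pi_y$ is positive at $\phi=0$ and changes sign exactly once on $(0,\pi/2)$. The height $z$ vanishes at $\phi=0$ and at $\phi=\pi/2$, because at both $w$ is real and $x\cdot y=0$. Hence $h_0'(0)>0$, and $h_0>0$ on $(0,R)$. At $\phi=\pi/2$ the function $r$ has a non-degenerate maximum and $\pi_y'\ne0$. So the front has an ordinary cusp edge over $|x|=R$.

\end{document}
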